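\documentclass{siamltex}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Controllability and Exponential Mixing for Incompressible Piecewise Deterministic Markov Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle


\bigskip\textbf{Abstract. }Random switching between divergence-free vector fields on a closed manifold is almost surely exponentially mixing whenever the associated control system is controllable and carries none of three explicit rigid structures. All $n$-point motions then have a spectral gap, uniformly in $n$ and in the diffusivity. In dimension at most four, and on tori and spheres of every dimension, the condition is also necessary.

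\section{Introduction\label{Section1}}

We study the mixing properties of Piecewise Deterministic Markov Processes (PDMP) which arise by random switching between finitely many incompressible flows on a closed manifold $M$. General background on PDMP can be found in Davis \cite{Davis}. By the work of Bakhtin and Hurth \cite{BH}, Bena\"{\i}m, Le Borgne, Malrieu and Zitt \cite{BBMZ} and Bena\"{\i}m, Colonius and Lettau \cite{BCL}, the long-time behaviour of a single particle is governed by a deterministic control system: its invariant control sets carry the invariant measures, and Lie algebra rank conditions give uniqueness and convergence. Mixing concerns several particles subject to the same switching signal. Their control system is never controllable, since the diagonal is invariant. We will prove that the one-particle system nevertheless decides the question.

Our only standing hypothesis is that the flows generate a transitive group, which follows from the usual rank condition. We show (Theorems \ref{thm_gap} and \ref{thm_mixing}) that, for all switching rates, the random flow mixes exponentially unless one of three obstructions is present. Either the flows act by rotations on a finite-dimensional space of functions, or a closed one-form is constant on each vector field, or a non-abelian analogue of the latter holds. The first two prevent exponential mixing for every control. The third cannot occur if $\dim M\leq4$, if $\chi(M)\neq0$, or if $\pi_{1}(M)$ has no non-abelian free subgroup. In these cases we obtain a complete characterization (Theorem \ref{thm_class}): if a single control mixes faster than a certain power of $t$, then almost every switching signal mixes exponentially. On every manifold, one hyperbolic zero of one vector field is enough, and on surfaces of genus at least two no further condition is needed. The third obstruction is not decided here. It contains the spectral gap problem for dense subgroups of compact Lie groups (Remark \ref{rem_open}).

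Exponential mixing of stochastic flows was proved by Dolgopyat, Kaloshin and Koralov \cite{DKK} under bracket conditions for the two-point and the projective motions. Their approach was developed by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP1,BBP2} and Blumenthal, Coti Zelati and Gvalani \cite{BCG}. Its hypotheses have to be verified model by model, as in Cooperman \cite{Coop}, Del Zotto and Nualart \cite{DN} and Shi \cite{Shi}. The work closest to ours is DeWitt and Dolgopyat \cite{DD} (see also DeWitt, Dolgopyat and Zhang \cite{DDZ}), where pseudodifferential operators yield spectral gaps for random diffeomorphisms which expand all covectors on average. All of these criteria are sufficient only. Example \ref{ex_hopf} gives exponentially mixing systems for which expansion on average of covectors and irreducibility of the two-point motion both fail. Unlike \cite{Coop}, we do not allow common zeros of the vector fields.

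In contrast to these papers, we use neither Lyapunov exponents nor Harris' theorem in the proof of mixing. If there is no spectral gap, a microlocal defect measure gives an invariant measure on the cosphere bundle. Deriving a gap from the absence of such measures goes back to Furstenberg \cite{Fur}; compare Bekka and Guivarc'h \cite{BG} for nilmanifolds, and \cite{DD}. Here such measures may well exist. The main new step, Theorem \ref{thm_factor}, shows that they produce a factor of lower dimension, and this permits an induction on $\dim M$. We also use a finiteness argument modelled on Tanaka \cite{Tan} and a device from Bekka's theory of amenable representations \cite{Bek}.

Section \ref{Section2} introduces the obstructions and analyzes the control system. Section \ref{Section3} excludes almost invariant functions of two particles. Section \ref{Section4} deduces the spectral gap for the PDMP, and Section \ref{Section5} contains the results on mixing.

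\textbf{Notation.} Manifolds, vector fields and forms are $C^{\infty}$. The flow of a vector field $Y$ is $e^{tY}$, and $S^{\ast}M$ is the bundle of rays in $T^{\ast}M$. Functions may be complex valued, and $L_{0}^{2}$ consists of the square integrable functions with mean zero. On $L_{0}^{2}(M)$ we use the Sobolev norms $\Vert f\Vert_{H^{s}}=\Vert(-\Delta)^{s/2}f\Vert$. The value of $C$ may change from line to line.

\section{Controllability properties\label{Section2}}

This section is deterministic. Let $M$ be a closed connected Riemannian manifold of dimension $d$, with volume $\vol$ of total mass one. Let $F^{i}$, $i\in E=\{0,\ldots,m\}$, be divergence-free vector fields with flows $\Phi_{t}^{i}$. The associated control system is
\begin{equation}
\dot{x}=\sum_{i\in E}v_{i}(t)F^{i}(x), \label{CS}
\end{equation}
with measurable controls $v$ taking values in the unit simplex. Its solutions are denoted by $\varphi(t,x,v)$. We assume throughout:
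\begin{equation}
\text{the group }G_{0}\text{ generated by the }\Phi_{t}^{i},\ t\in\R,\ i\in E,\text{ acts transitively on }M. \label{trans}
\end{equation}
This holds if any two points can be joined by switching between the flows. By the Chow--Rashevskii theorem it also holds if the Lie algebra generated by the $F^{i}$ has rank $d$ at every point.

Let $G$ be the $C^{\infty}$-closure of $G_{0}$, and let $\fg$ be the $C^{\infty}$-closed linear span of the fields $g_{\ast}F^{i}$, $g\in G_{0}$. The space $\fg$ is $G$-invariant, and it is a Lie algebra since brackets are limits of difference quotients. By the Lie--Trotter formula, $e^{tY}\in G$ for all $Y\in\fg$. By Sussmann's orbit theorem \cite{Sus}, $\fg$ spans every tangent space. We write $G_{x}$ for the stabilizer of $x$ and $\fg_{x}=\{Y\in\fg\mid Y(x)=0\}$, so that $\fg/\fg_{x}=T_{x}M$.

On the continuous dual $\fg^{\ast}$, the group $G$ and the Lie algebra $\fg$ act by
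\[
(gw)(X)=w(g_{\ast}^{-1}X),\qquad(Yw)(X)=w([X,Y]).
\]
The derivative of $e^{tY}w$ at $t=0$ is $-Yw$. The map
\[
\mu:T^{\ast}M\rightarrow\fg^{\ast},\qquad\mu(\xi)(X)=\langle\xi,X(x)\rangle\text{ for }\xi\in T_{x}^{\ast}M,
\]
is equivariant. It identifies $T_{x}^{\ast}M$ with the annihilator of $\fg_{x}$.

Choose $X_{1},\ldots,X_{N}\in\fg$ spanning all tangent spaces and put $\Psi_{s}=e^{s_{1}X_{1}}\cdots e^{s_{N}X_{N}}$. On a small ball around $0\in\R^{N}$, the map $s\mapsto\Psi_{s}(y)$ is a submersion for every $y$. This has two consequences. First, an equivariant family of finite-dimensional subspaces of $T_{y}M$, $T_{y}^{\ast}M$ or $\fg^{\ast}$ has constant dimension and is smooth in $y$. (In $\fg^{\ast}$ this means that there are local bases whose values on each $X\in\fg$ are smooth.) Second, for smooth $a$ with compact support in the ball, the operator
\begin{equation}
f\mapsto\int a(s)\,f\circ\Psi_{s}\,ds \label{smooth}
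\end{equation}
has a smooth kernel.

\begin{lemma}
\label{lem_reg}(i) The only $G$-invariant probability measure on $M$ is $\vol$.

(ii) A finite-dimensional $G_{0}$-invariant subspace of $L^{2}(M)$ consists of smooth functions.

(iii) Every $G$-invariant probability measure $\sigma$ on $S^{\ast}M$ has a disintegration $(\sigma_{y})_{y\in M}$ with $g\sigma_{y}=\sigma_{gy}$ for all $g\in G$ and all $y\in M$.
\end{lemma}

\begin{proof}
Fix $a\geq0$ as in (\ref{smooth}) with integral one.

(i) An invariant measure is fixed by the adjoint of (\ref{smooth}). So it has a smooth density, which is constant by (\ref{trans}).

(ii) The subspace is $G$-invariant by continuity. If $u$ is the vector formed by a basis, then $u\circ\Psi_{s}=R(s)u$, where $R(s)$ is a product of continuous one-parameter matrix groups and hence smooth. Thus $u=\int a(s)R(s)^{-1}u\circ\Psi_{s}\,ds$ is smooth.

(iii) By (i), $\sigma$ projects to $\vol$. Take any disintegration $(\sigma_{y}^{\prime})$. For each $g$ it is equivariant almost everywhere, so
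\[
\sigma_{y}:=\int a(s)\,\Psi_{s}^{-1}\sigma_{\Psi_{s}(y)}^{\prime}\,ds
\]
equals $\sigma_{y}^{\prime}$ for almost all $y$. For continuous $f$, the bounded function $k(s,z)=\int f\circ\Psi_{s}^{-1}d\sigma_{z}^{\prime}$ is continuous in $s$, uniformly in $z$. It is therefore a uniform limit of finite sums $\sum_{j}a_{j}(s)k(s_{j},z)$ with smooth $a_{j}$. By (\ref{smooth}), $\sigma_{y}$ is weakly continuous in $y$, and so equivariance holds everywhere.
\end{proof}

Let $\fk$ be a compact simple Lie algebra and $K$ the corresponding simply connected compact group. Suppose that a $\fk$-valued one-form $\omega$ on $M$ satisfies
\begin{equation}
d\omega(X,Y)=-[\omega(X),\omega(Y)]. \label{MC}
\end{equation}
Then there is a developing map $\delta:\tilde{M}\rightarrow K$ on the universal cover with $\delta^{-1}d\delta=\omega$. A deck transformation multiplies $\delta$ from the left by an element of $K$, and these elements form the holonomy group $\Gamma\subset K$ (cf. Molino \cite{Mol}).

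\begin{definition}
\label{def_rigid}System (\ref{CS}) is rigid if at least one of the following holds.

(O1) There are a nonconstant smooth map $u$ from $M$ to a Euclidean space and skew-symmetric matrices $A_{i}$ with $F^{i}u=A_{i}u$ for all $i$.

(O2) There is a closed one-form $\alpha\neq0$ such that every $\alpha(F^{i})$ is constant.

(O3) There is a one-form $\omega$ with values in a compact simple Lie algebra which is onto at every point, satisfies (\ref{MC}) and has dense holonomy group, such that every $\omega(F^{i})$ is constant.
\end{definition}

By Lemma \ref{lem_reg}(ii), (O1) holds if and only if some finite-dimensional $G_{0}$-invariant subspace of $L^{2}(M)$ contains a nonconstant function. The next result gives simple ways of excluding rigidity.

\begin{proposition}
\label{prop_exclude}(i) A rigid system preserves a positive semidefinite symmetric $2$-tensor $q$ of constant positive rank. In particular, no $Y\in\fg$ has a hyperbolic zero.

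(ii) Condition (O3) fails if $d\leq4$, if $\chi(M)\neq0$, or if $\pi_{1}(M)$ has no non-abelian free subgroup.
\end{proposition}

\begin{proof}
(i) Take $q=|du|^{2}$, $\alpha^{2}$ or $|\omega|^{2}$, with an invariant norm on $\fk$. In the last two cases invariance follows from Cartan's formula, which gives $L_{F^{i}}\alpha=0$ and $L_{F^{i}}\omega=-[\omega(F^{i}),\omega]$. The rank is constant by (\ref{trans}). At a hyperbolic zero $x$ of $Y$, all stable and all unstable vectors would be null for $q_{x}$, which forces $q_{x}=0$.

(ii) Assume (O3). The components of $\omega$ vanish nowhere, so $\chi(M)=0$. The dense subgroup $\Gamma$ is not virtually solvable. By the Tits alternative \cite{Tits} it contains a non-abelian free group, and hence so does $\pi_{1}(M)$. Finally, vector fields on $M$ on which $\omega$ is constant are complete, and their lifts project under $\delta$ to left invariant fields. Thus $\delta$ is a locally trivial fibration, with connected fibres because $K$ is simply connected. If $d\leq4$, then $\dim K=3$ and the fibres are points, circles or lines. Hence $\tilde{M}$ is compact or has two ends. Then $\pi_{1}(M)$ is virtually cyclic, a contradiction.
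\end{proof}

The mixing produced by a control $v$ is measured by
\[
\mathcal{E}_{v}(t)=\sup\Big\{\Big|\int_{M}f(x)\,g(\varphi(t,x,v))\,d\vol\Big|\ \Big|\ f,g\in L_{0}^{2}(M),\ \Vert f\Vert_{H^{1}},\Vert g\Vert_{H^{1}}\leq1\Big\}.
\]

\begin{proposition}
\label{prop_slow}Let $\ell$ be the first Betti number of $M$. If (O1) or (O2) holds, there is $c>0$ such that $\mathcal{E}_{v}(t)\geq ct^{-2\ell}$ for all controls $v$ and all $t\geq1$.
\end{proposition}

\begin{proof}
Write $\varphi_{t}=\varphi(t,\cdot,v)$. Assume (O1). The mean of $u$ is annihilated by all $A_{i}$, so we may subtract it. Then $u\circ\varphi_{t}=R_{t}u$ with orthogonal matrices $R_{t}$, and $\int\langle u\circ\varphi_{t},R_{t}u\rangle\,d\vol=\Vert u\Vert^{2}$. Hence $\mathcal{E}_{v}(t)\geq c$.

Assume (O2). Some $\alpha(F^{i})$ is nonzero, since otherwise the invariant form $\alpha$ would annihilate $\fg$. Write $\alpha=\sum_{j=1}^{\ell}\beta_{j}\alpha_{j}+dh$ with closed forms $\alpha_{j}$ having integer periods. For $T\in\mathbb{N}$, Dirichlet's theorem gives integers $1\leq n\leq T^{\ell}$ and $p_{j}$ with $|n\beta_{j}-p_{j}|\leq1/T$. The form $\theta=\sum_{j}p_{j}\alpha_{j}+n\,dh$ has integer periods and satisfies $|\theta-n\alpha|\leq C/T$. So there is $f$ with
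\[
|f|=1,\qquad df=2\pi\sqrt{-1}\,f\theta,\qquad|df|\leq CT^{\ell}.
\]
From $\int F^{i}f\,d\vol=0$ we get $|\int f\,d\vol|\leq C/T$. Integrating $\theta$ along trajectories gives $|f\circ\varphi_{t}-c_{t}f|\leq Ct/T$ for a constant $c_{t}$ of modulus one. Choose $T$ comparable to a large fixed multiple of $t$. After subtracting means, the correlation of $\bar{f}$ and $f\circ\varphi_{t}$ is at least $1/2$ in modulus, and the assertion follows.
\end{proof}

Rigidity will be detected in $\fg^{\ast}$. A linear action is called conformal if it preserves some inner product up to scalar factors.

\begin{lemma}
\label{lem_W}Let $W\neq0$ be a finite-dimensional $G_{0}$-invariant subspace of $\fg^{\ast}$ which is spanned by elements of $\mu(T^{\ast}M)$ and on which $G_{0}$ acts conformally. Then the system is rigid.
\end{lemma}

\begin{proof}
The annihilator $W^{\perp}\subset\fg$ is closed and invariant, hence an ideal. Let $Y\mapsto\bar{Y}$ be the projection onto $\mathfrak{l}=\fg/W^{\perp}=W^{\ast}$. The flow $\Phi_{t}^{i}$ acts on $\mathfrak{l}$ by the conformal map $\exp(-t\ad\bar{F}^{i})$. This map fixes $\bar{F}^{i}$, and it is the identity if $\bar{F}^{i}=0$. So $G$ acts on $\mathfrak{l}$ and on $W$ by isometries.

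The subspaces $W_{x}=W\cap\mu(T_{x}^{\ast}M)$ form an equivariant family which spans $W$. If they are proper, the orthogonal projection $u(x)$ onto $W_{x}$ is nonconstant and satisfies $u(gx)=gu(x)g^{-1}$. This gives (O1).

Otherwise $\fg_{x}\subset W^{\perp}$ for all $x$. Then $\omega(Y(x))=\bar{Y}$, $Y\in\fg$, defines an $\mathfrak{l}$-valued one-form which is onto at every point and constant on each $Y\in\fg$. For $X,Y\in\fg$ we have $d\omega(X,Y)=-\omega([X,Y])$, which is (\ref{MC}). Since $\mathfrak{l}$ has an invariant inner product, it is a direct sum of one-dimensional and compact simple ideals. Project $\omega$ onto one of them. If it is one-dimensional, we obtain (O2). If it is simple and $\Gamma$ is dense, we obtain (O3). In the remaining case $\delta$ induces a submersion of $M$ onto $\overline{\Gamma}\backslash K$, a manifold of positive dimension, under which the flows become right translations. The Peter--Weyl theorem then gives (O1).
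\end{proof}

We need a standard consequence of Furstenberg's lemma. We say that a measure on rays charges a subspace if the set of rays in that subspace has positive measure.

\begin{lemma}
\label{lem_Fur}Let a group generated by one-parameter subgroups act linearly on a real vector space and preserve a finite measure on its rays. If the measure charges some finite-dimensional subspace, then it charges an invariant finite-dimensional subspace $W$ on which the action is conformal, and it charges no proper subspace of $W$.
\end{lemma}

\begin{proof}
Among the charged subspaces of minimal dimension, any two distinct ones intersect in a null set. So the maximal mass is attained, by finitely many of them, and the group permutes these. Since $\R$ has no proper subgroup of finite index, each of them is invariant. Let $W$ be one. By Furstenberg's lemma (\cite{Fur}, \cite[Section 3.2]{Zim}), the stabilizer in $PGL(W)$ of a probability measure which charges no proper subspace is compact. Hence the action on $W$ is conformal.
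\end{proof}

For $x\in M$ let $V_{x}\subset T_{x}^{\ast}M$ be the sum of all subspaces which are invariant under the group generated by $\{e^{tY}\mid Y\in\fg_{x},\,t\in\R\}$ and on which this group acts conformally. The $V_{x}$ form a $G$-invariant subbundle $V$.

\begin{lemma}
\label{lem_V}(i) Every $G$-invariant probability measure on $S^{\ast}M$ is carried by the rays in $V$.

(ii) Let $A=\mu(V_{x})$ and $0\neq w\in A$. Then there is $Y\in\fg$ with $Y(x)\neq0$ and $Yw\in A$.
\end{lemma}

\begin{proof}
(i) Take $\sigma_{x}$ as in Lemma \ref{lem_reg}(iii). Its restriction to the complement of $V_{x}$ is $G_{x}$-invariant. If it were nonzero, then by Lemma \ref{lem_Fur} it would charge one of the subspaces whose sum is $V_{x}$, which is absurd.

(ii) Put $\fh=\fg_{x}$, so that $\fh A\subset A$. Suppose that $Yw\in A$ holds only for $Y\in\fh$. Then $\fg_{w}=\{Y\mid Yw=0\}$ lies in $\fh$, and $\fh/\fg_{w}$ embeds in $A$. Hence $T=\fg/\fg_{w}$ has finite positive dimension, and $\Omega(X,X^{\prime})=w([X,X^{\prime}])$ is a symplectic form on $T$. Since $w$ vanishes on $\fh$, it defines a functional on $T$. So there is $Y\in\fg$ with
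\[
w([Y,X])=w(X)\quad\text{for all }X\in\fg.
\]
This says $Yw=-w$. Consequently $Y\in\fh$, and $\ad Y$ preserves $\fh$ and $\fg_{w}$. By the Jacobi identity,
\[
\Omega([Y,X],X^{\prime})+\Omega(X,[Y,X^{\prime}])=w([Y,[X,X^{\prime}]])=\Omega(X,X^{\prime}).
\]
Thus $\ad Y-\frac{1}{2}$ is infinitesimally symplectic, and $\ad Y$ has trace $\frac{1}{2}\dim T>0$ on $T$.

We compute the trace in a second way. On $\fg/\fh=T_{x}M$ it equals $-\operatorname{div}Y(x)=0$. The space $\fh/\fg_{w}$ is a quotient of the image of $\fh$ in $\mathfrak{gl}(V_{x})$. This image embeds in a finite direct sum of Lie algebras $\R\oplus\mathfrak{so}(k)$, on which $\ad Y$ is skew-symmetric. So the trace on $\fh/\fg_{w}$ vanishes as well, a contradiction.
\end{proof}

The following algebraic lemma is a variant of Tanaka's finiteness criterion \cite{Tan}.

\begin{lemma}
\label{lem_Tanaka}Let $\fn=\fn_{1}\oplus\cdots\oplus\fn_{r}$ be a finite-dimensional graded real Lie algebra generated by $\fn_{1}$. Let $\mathcal{M}=\bigoplus_{j\geq0}\mathcal{M}_{j}$ be a graded $\fn$-module generated by $\mathcal{M}_{0}$, with $\dim\mathcal{M}_{0}<\infty$. Suppose that there is no pair of nonzero linear maps $\zeta:\fn_{1}\rightarrow\mathbb{C}$, $c:\mathcal{M}\rightarrow\mathbb{C}$ with
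\begin{equation}
c(Xa)=\zeta(X)c(a)\quad\text{for all }X\in\fn_{1},\ a\in\mathcal{M}. \label{char}
\end{equation}
Then $\dim\mathcal{M}<\infty$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fn$. If $\fn=\fn_{1}$, then $\mathcal{M}$ is a finitely generated module over a polynomial ring. By Nakayama's lemma, every point $\zeta\neq0$ in the support of its complexification yields a pair satisfying (\ref{char}). So the support is contained in $\{0\}$, and the Nullstellensatz gives $\dim\mathcal{M}<\infty$.

Otherwise take $0\neq z\in\fn_{r}$, $r\geq2$. This element is central and is a sum of brackets. The $(\fn/\R z)$-module $\mathcal{M}/z\mathcal{M}$ satisfies the hypothesis, so it is finite-dimensional. By induction on the degree, lifts of a homogeneous basis generate $\mathcal{M}$ over $\R[z]$. Hence $\mathcal{M}\otimes_{\R[z]}\R(z)$ has finite dimension $k$ over the field $\R(z)$, and $\fn$ acts on it linearly over this field. The trace of $z$ is $kz$, and it vanishes because $z$ is a sum of commutators. So $k=0$. Thus $\mathcal{M}$ is a finitely generated torsion module over $\R[z]$, and $\dim\mathcal{M}<\infty$.
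\end{proof}

A \emph{factor} of the system is a smooth fibration $p:M\rightarrow B$ with connected fibres under which all $F^{i}$ project to vector fields on $B$. We allow $B$ to be a point. The projected system satisfies (\ref{trans}) and preserves $\vol_{B}=p_{\ast}\vol$. If it is rigid, then so is the system on $M$: the objects $u,\alpha,\omega$ pull back, and $\pi_{1}(M)\rightarrow\pi_{1}(B)$ is onto.

\begin{theorem}
\label{thm_factor}Suppose that $V\neq0$. Then there are a factor $p:M\rightarrow B$ with $\dim B<d$ and a smooth family of finite-dimensional subspaces $U_{b}\subset\fg^{\ast}$, $b\in B$, such that
\[
\mu(V_{y})\subset U_{p(y)}\quad\text{for all }y\in M.
\]
\end{theorem}

\begin{proof}
Fix $x$ and put $\fh=\fg_{x}$, $A=\mu(V_{x})$. For $w\in A$ let $D_{w}\subset T_{x}M$ be the kernel of the linear map
\[
T_{x}M\rightarrow(A+\fg A)/A,\qquad Y(x)\mapsto Yw+A.
\]
The target is finite-dimensional and the map is linear in $w$. So it has maximal rank on an open dense set $A^{\prime}\subset A$, on which $D_{w}$ is continuous. Let $D$ be the span of the $D_{w}$, $w\in A^{\prime}$. This space is $G_{x}$-invariant, and $D\neq0$ by Lemma \ref{lem_V}(ii). Define
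\begin{gather*}
\fd_{0}=\fh,\qquad\fd_{1}=\{Y\in\fg\mid Y(x)\in D\},\qquad\fd_{j+1}=\fd_{j}+[\fd_{1},\fd_{j}]\quad(j\geq1),\\
A_{-1}=0,\qquad A_{0}=A,\qquad A_{j+1}=A_{j}+\fd_{1}A_{j}\quad(j\geq0).
\end{gather*}
All these spaces are $G_{x}$-invariant. We have $[\fh,\fd_{1}]\subset\fd_{1}$ and $\fh A\subset A$, so induction and the Jacobi identity give $[\fd_{j},\fd_{k}]\subset\fd_{j+k}$ and $\fd_{j}A_{k}\subset A_{j+k}$ for $j,k\geq0$. Hence
\[
\fn=\bigoplus_{j\geq1}\fd_{j}/\fd_{j-1}
\]
is a graded Lie algebra of dimension at most $d$, generated by $\fn_{1}=D$. Likewise $\mathcal{M}=\bigoplus_{j\geq0}A_{j}/A_{j-1}$ is a graded $\fn$-module generated by $A$. In $\mathcal{M}$ we have $Xw=0$ whenever $w\in A^{\prime}$ and $X\in D_{w}$.

Let $(\zeta,c)$ satisfy (\ref{char}) with $c\neq0$. Since $A$ generates $\mathcal{M}$, the restriction of $c$ to $A$ is nonzero, and so $c(w)\neq0$ for a dense set of $w\in A^{\prime}$. For these $w$ and $X\in D_{w}$, the identity $\zeta(X)c(w)=c(Xw)=0$ shows that $\zeta$ vanishes on $D_{w}$. By continuity it vanishes on $D_{w}$ for all $w\in A^{\prime}$, so $\zeta=0$. Lemma \ref{lem_Tanaka} now shows that $U=\bigcup_{j}A_{j}$ is finite-dimensional. It contains $A$ and is invariant under $G_{x}$ and $\fd_{1}$.

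Put $U_{gx}=gU$ for $g\in G$. This is a well-defined equivariant family with $\mu(V_{y})\subset U_{y}$. The spaces $U_{y}+\fg U_{y}$ are also finite-dimensional and equivariant. By compactness there is a finite-dimensional subspace $\mathfrak{f}\subset\fg$ such that restriction to $\mathfrak{f}$ is injective on all of them. Then $\beta(y)=U_{y}|_{\mathfrak{f}}$ defines a smooth map into a Grassmannian of $\mathfrak{f}^{\ast}$, and
\[
\ker d\beta_{y}=\{Y(y)\mid Y\in\fg,\ YU_{y}\subset U_{y}\}.
\]
The right hand side is a $G$-invariant subbundle which does not depend on $\mathfrak{f}$ and contains $D$ at $x$. So $\beta$ has constant rank less than $d$.

The connected components of the level sets of $\beta$ are the compact leaves of a $G$-invariant foliation. They have trivial holonomy, because $\beta$ is injective on small transversals. By Reeb's stability theorem they are the fibres of a fibration $p:M\rightarrow B$, and this is a factor with $\dim B<d$. Since $\mathfrak{f}$ can be enlarged arbitrarily without changing the fibres, $U_{y}$ is constant along them.
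\end{proof}

\section{Almost invariant functions\label{Section3}}

We now let the flows act diagonally on products of $M$. A sequence of unit vectors $\psi_{n}\in L^{2}(M\times M)$ is \emph{almost invariant} if
\[
\Vert\psi_{n}\circ\Phi_{t}^{i}-\psi_{n}\Vert\rightarrow0\quad\text{for all }i\in E\text{ and }t\in\R.
\]
The system has the \emph{gap property} if $L_{0}^{2}(M\times M)$ contains no such sequence.

We recall the following from G\'{e}rard \cite{Ger}. Let $\psi_{n}$ be unit vectors in $L^{2}$ of a closed manifold which converge weakly to zero. Along a subsequence there is a probability measure $\nu$ on the cosphere bundle, the defect measure, such that $\langle P\psi_{n},\psi_{n}\rangle$ converges to the $\nu$-integral of the principal symbol of $P$, for every classical pseudodifferential operator $P$ of order zero. If $P$ is a first order differential operator and $P\psi_{n}$ is bounded in $L^{2}$, then the principal symbol of $P$ vanishes on the support of $\nu$.

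\begin{lemma}
\label{lem_defect}Suppose that (O1) fails, and let $\psi_{n}\in L_{0}^{2}(M\times M)$ be almost invariant. Then, along a subsequence, there is a $G$-invariant probability measure $\nu$ on $S^{\ast}(M\times M)$ whose projection to $M\times M$ is the weak limit of $|\psi_{n}|^{2}\vol^{2}$, and
\begin{equation}
\mu(\xi)+\mu(\eta)=0\quad\text{for all }(\xi,\eta)\in\operatorname{supp}\nu. \label{moment}
\end{equation}
\end{lemma}

\begin{proof}
A weak limit point $\psi$ of the sequence is invariant and has mean zero. The Hilbert--Schmidt operator $H$ with kernel $\psi$ commutes with $G_{0}$. So the eigenspaces of $H^{\ast}H$ and $HH^{\ast}$ for nonzero eigenvalues are finite-dimensional and invariant. Since (O1) fails, they consist of constants. Hence $\psi$ is constant, and $\psi=0$. Thus $\psi_{n}$ converges weakly to zero. Let $\nu$ be a defect measure. Multiplication operators identify its projection.

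Conjugation by a diffeomorphism transforms principal symbols by its cotangent lift. Almost invariance therefore implies that $\nu$ is invariant under $G_{0}$, and hence under $G$. Fix $i$ and put $\psi_{n}^{\prime}=\int_{0}^{1}\psi_{n}\circ\Phi_{t}^{i}\,dt$. By dominated convergence $\Vert\psi_{n}^{\prime}-\psi_{n}\Vert\rightarrow0$, so $\psi_{n}^{\prime}$ has the same defect measure. Its derivative along the diagonal field $F^{i}$ is $\psi_{n}\circ\Phi_{1}^{i}-\psi_{n}$, which is bounded. Hence $\mu(\xi)+\mu(\eta)$ annihilates $F^{i}$ on the support of $\nu$. As the support is invariant, it annihilates all $g_{\ast}F^{i}$, and so all of $\fg$.
\end{proof}

The next theorem is the core of the paper.

\begin{theorem}
\label{thm_core}A system which is not rigid has the gap property.
\end{theorem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Suppose that the system is not rigid and that $\psi_{n}\in L_{0}^{2}(M\times M)$ is almost invariant. Let $\nu$ be given by Lemma \ref{lem_defect}, and let $(\xi,\eta)$ be a random ray with law $\nu$ and base point $(x,y)$. Since $\mu$ is injective on each fibre, (\ref{moment}) shows that $\xi$ and $\eta$ are both nonzero. The laws of their rays are $G$-invariant measures on $S^{\ast}M$. By Lemma \ref{lem_V}(i), $\xi,\eta\in V$ almost surely, and in particular $V\neq0$. Take $p:M\rightarrow B$ and $U_{b}$ from Theorem \ref{thm_factor}, and put $b=p(x)$, $b^{\prime}=p(y)$. Then
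\begin{equation}
\mu(\xi)=-\mu(\eta)\in U_{b}\cap U_{b^{\prime}}\quad\text{almost surely.} \label{both}
\end{equation}

We claim that $b$ and $b^{\prime}$ are independent with law $\vol_{B}$. Define $k_{n}\geq0$ on $B\times B$ by letting $k_{n}^{2}$ be the conditional expectation of $|\psi_{n}|^{2}$ given $p\times p$. Then $\Vert k_{n}\Vert=1$, and the triangle inequality in the fibres gives
\[
\Vert k_{n}\circ\Phi_{t}^{i}-k_{n}\Vert\leq\Vert\psi_{n}\circ\Phi_{t}^{i}-\psi_{n}\Vert\rightarrow0.
\]
The system on $B$ is not rigid, so it has the gap property by the induction hypothesis. Hence $k_{n}$ minus its mean tends to zero in $L^{2}$. It follows that $k_{n}^{2}\rightarrow1$ in $L^{1}(B\times B)$, which proves the claim.

Let $r=\dim U_{b}$. Conditionally on $b$, take independent copies $(\xi_{j},b_{j}^{\prime})$, $j=0,\ldots,r$, of $(\xi,b^{\prime})$. By the claim, $b,b_{0}^{\prime},\ldots,b_{r}^{\prime}$ are independent. The $r+1$ nonzero vectors $\mu(\xi_{j})\in U_{b}$ are linearly dependent. By (\ref{both}) there is thus an index $j\geq1$ such that, with positive probability,
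\[
\mu(\xi_{j})\in\operatorname{span}\{\mu(\xi_{0}),\ldots,\mu(\xi_{j-1})\}\subset U_{b_{0}^{\prime}}+\cdots+U_{b_{j-1}^{\prime}}.
\]
Given $b$, the variable $\xi_{j}$ is independent of $(b_{0}^{\prime},\ldots,b_{j-1}^{\prime})$, and the conditional law of the latter does not depend on $b$. So $\xi_{j}$ is independent of $(b_{0}^{\prime},\ldots,b_{j-1}^{\prime})$. By Fubini's theorem, the law of the ray of $\mu(\xi)$ charges a fixed finite-dimensional subspace of $\fg^{\ast}$.

This law is $G_{0}$-invariant, so Lemma \ref{lem_Fur} provides an invariant subspace $W$ with conformal action. Since $W$ is charged and its proper subspaces are not, it is spanned by elements of $\mu(T^{\ast}M)$. By Lemma \ref{lem_W} the system is rigid, a contradiction.
\end{proof}

Following Bekka \cite{Bek}, we pass from two particles to arbitrary tensor products. Write $\mathcal{U}_{t}^{i}f=f\circ\Phi_{t}^{i}$.

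\begin{lemma}
\label{lem_tensor}Assume the gap property. Then there are no Hilbert spaces $\mathcal{H}_{k}$, unitary operators $R_{k}(i,t)$ on $\mathcal{H}_{k}$ and unit vectors $u_{k}\in L_{0}^{2}(M)\otimes\mathcal{H}_{k}$ such that
\[
\Vert(\mathcal{U}_{t}^{i}\otimes R_{k}(i,t))u_{k}-u_{k}\Vert\rightarrow0\quad\text{for all }i\text{ and }t.
\]
In particular, there are no integers $n_{k}$, purely imaginary numbers $z_{k}$ and unit vectors $u_{k}\in L_{0}^{2}(M^{n_{k}})$ with $\Vert\mathcal{U}_{t}^{i}u_{k}-e^{z_{k}t}u_{k}\Vert\rightarrow0$ for all $i$ and $t$.
\end{lemma}

\begin{proof}
Regard $u_{k}$ as a Hilbert--Schmidt operator $H_{k}:\mathcal{H}_{k}^{\ast}\rightarrow L_{0}^{2}(M)$. The positive operators $\varrho_{k}=H_{k}H_{k}^{\ast}$ have trace one, and $\mathcal{U}_{t}^{i}\varrho_{k}\mathcal{U}_{-t}^{i}-\varrho_{k}\rightarrow0$ in the trace norm. The Powers--St{\o}rmer inequality \cite{PS} states that $\Vert\varrho^{1/2}-\tilde{\varrho}^{1/2}\Vert_{HS}^{2}\leq\Vert\varrho-\tilde{\varrho}\Vert_{\mathrm{tr}}$ for positive trace class operators. So the integral kernels of $\varrho_{k}^{1/2}$ form an almost invariant sequence in $L_{0}^{2}(M\times M)$, a contradiction.

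For the second assertion, decompose a function according to the first variable on which it depends. This gives an equivariant isometry
\[
L_{0}^{2}(M^{n})\cong L_{0}^{2}(M)\otimes\bigoplus_{a=1}^{n}L^{2}(M^{n-a}),
\]
and the scalar $e^{-z_{k}t}$ can be absorbed in $R_{k}(i,t)$.
\end{proof}

\section{Piecewise Deterministic Markov Processes\label{Section4}}

Let $(I_{t})_{t\geq0}$ be an irreducible Markov chain on $E$ with constant jump rates $q_{ij}$, generator $Q$ and stationary law $\varpi$. The equation $\dot{x}_{t}=F^{I_{t}}(x_{t})$ defines a random flow $\Theta_{t}$ on $M$, and $(x_{t},I_{t})$ is the PDMP of \cite{BH,BBMZ,BCL} with rates independent of the position.

We consider $n$ particles driven by the same signal, and we allow a diffusivity $\kappa\geq0$. Given $(I_{t})$, the particles move independently with generator $F^{I_{t}}+\kappa\Delta$. The resulting Markov process on $M^{n}\times E$ has the generator
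\[
(Lf)_{i}=F^{i}f_{i}+\kappa\Delta f_{i}+\sum_{j\neq i}q_{ij}(f_{j}-f_{i}),\qquad f_{i}=f(\cdot,i),
\]
where $F^{i}$ acts diagonally and $\Delta$ is the Laplacian of $M^{n}$. Its semigroup $P_{t}^{n,\kappa}$ preserves $\vol^{n}\otimes\varpi$ and is a strongly continuous contraction semigroup on the corresponding space $L_{0}^{2}$. It preserves smooth functions, which therefore form a core.

We will use the following form of the Gearhart--Pr\"{u}ss theorem, due to Wei \cite[Theorem 1.3]{Wei}. If $L$ generates a contraction semigroup on a Hilbert space and $\Vert(L-z)f\Vert\geq\gamma\Vert f\Vert$ for all purely imaginary $z$ and all $f$ in the domain, then $\Vert e^{tL}\Vert\leq e^{\pi/2-\gamma t}$ for $t\geq0$.

\begin{theorem}
\label{thm_gap}Suppose that system (\ref{CS}) is not rigid. Then for every irreducible $Q$ there is $\gamma>0$ such that, for all $n\geq1$, $\kappa\geq0$ and $t\geq0$,
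\begin{equation}
\Vert P_{t}^{n,\kappa}f\Vert\leq e^{\pi/2-\gamma t}\Vert f\Vert\quad\text{for all }f\in L_{0}^{2}(M^{n}\times E). \label{gap}
\end{equation}
\end{theorem}

\begin{proof}
Let $f$ be smooth with mean zero and $\Vert f\Vert=1$. Let $z$ be purely imaginary and suppose that $\Vert(L-z)f\Vert\leq\varepsilon\leq1$. The constants below do not depend on $n,\kappa,z$ or $f$. Taking the real part of $\langle(L-z)f,f\rangle$ gives
\[
\kappa\sum_{i}\varpi_{i}\Vert\nabla f_{i}\Vert^{2}+\frac{1}{2}\sum_{i\neq j}\varpi_{i}q_{ij}\Vert f_{i}-f_{j}\Vert^{2}\leq\varepsilon.
\]
Put $u=\sum_{i}\varpi_{i}f_{i}\in L_{0}^{2}(M^{n})$. By irreducibility $\Vert f_{i}-u\Vert\leq C\sqrt{\varepsilon}$, and so
\[
(F^{i}-z)f_{i}=r_{i}-\kappa\Delta f_{i}\quad\text{with }\Vert r_{i}\Vert\leq C\sqrt{\varepsilon}.
\]
The function $c(t)=e^{-zt}\langle\mathcal{U}_{t}^{i}f_{i},f_{i}\rangle$ satisfies
\[
|c^{\prime}(t)|=|\langle(F^{i}-z)f_{i},\mathcal{U}_{-t}^{i}f_{i}\rangle|\leq C\sqrt{\varepsilon}+\kappa\Vert\nabla f_{i}\Vert\,\Vert\nabla\mathcal{U}_{-t}^{i}f_{i}\Vert\leq Ce^{C|t|}\sqrt{\varepsilon}.
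\]
Here we used that the diagonal flow on $M^{n}$ has the same Lipschitz constant as the flow on $M$. Since $\Vert\mathcal{U}_{t}^{i}f_{i}-e^{zt}f_{i}\Vert^{2}=2\operatorname{Re}(c(0)-c(t))$, we conclude that
\[
\Vert\mathcal{U}_{t}^{i}u-e^{zt}u\Vert\leq Ce^{C|t|}\varepsilon^{1/4}\quad\text{and}\quad\Vert u\Vert\geq1-C\sqrt{\varepsilon}.
\]
By Theorem \ref{thm_core} and Lemma \ref{lem_tensor}, $\varepsilon$ is bounded below by a constant $\gamma>0$ independent of $n,\kappa,z$ and $f$. Wei's theorem gives (\ref{gap}).
\end{proof}

\begin{remark}
The gap property involves only the vector fields, so it applies to other kinds of noise as well. Since $\Vert\mathcal{U}_{t}^{i}u-u\Vert\leq|t|\Vert F^{i}u\Vert$, Lemma \ref{lem_tensor} gives $\sum_{i}\Vert F^{i}u\Vert^{2}\geq c\Vert u\Vert^{2}$ for smooth $u\in L_{0}^{2}(M^{n})$, with $c>0$ independent of $n$. This is a spectral gap for all $n$-point motions of the Stratonovich equation $dx=\sum_{i}F^{i}(x)\circ dW^{i}$.
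\end{remark}

\section{Exponential mixing and its obstructions\label{Section5}}

We now turn to almost sure statements. Let $\mathcal{T}_{t}^{\kappa}$ be the random solution operator on $L_{0}^{2}(M)$ of the advection-diffusion equation
\[
\partial_{t}\rho+F^{I_{t}}\rho=\kappa\Delta\rho.
\]
For $\kappa=0$ we have $\mathcal{T}_{t}^{0}f=f\circ\Theta_{t}^{-1}$, and $\Vert\mathcal{T}_{t}^{0}\Vert_{H^{1}\rightarrow H^{-1}}=\mathcal{E}_{v}(t)$ for the control $v$ given by $(I_{t})$. The top Lyapunov exponent is
\[
\lambda_{1}=\lim_{T\rightarrow\infty}\frac{1}{T}\,\mathbb{E}_{\varpi}\int_{M}\log\Vert D\Theta_{T}(x)\Vert\,d\vol.
\]

\begin{theorem}
\label{thm_mixing}Suppose that system (\ref{CS}) is not rigid, and let $\gamma$ be as in Theorem \ref{thm_gap}. For every initial law of $(I_{t})$ the following holds.

(i) For all $f,g\in L_{0}^{2}(M)$ and all $\kappa,t\geq0$,
\[
\mathbb{E}|\langle\mathcal{T}_{t}^{\kappa}f,g\rangle|^{2}\leq Ce^{-\gamma t}\Vert f\Vert^{2}\Vert g\Vert^{2}.
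\]

(ii) There are random variables $\Xi_{\kappa}$ with $\sup_{\kappa\geq0}\mathbb{E}\,\Xi_{\kappa}^{2d}<\infty$ such that, for each $\kappa\geq0$, almost surely
\[
\Vert\mathcal{T}_{t}^{\kappa}f\Vert_{H^{-1}}\leq\Xi_{\kappa}\,e^{-\gamma t/(4d)}\Vert f\Vert_{H^{1}}\quad\text{for all }t\geq0\text{ and all }f\in H^{1}\cap L_{0}^{2}(M).
\]

(iii) $\lambda_{1}\geq2\gamma/d>0$.
\end{theorem}

\begin{proof}
Every initial law is bounded by a multiple of $\varpi$, so we may assume that $(I_{t})$ is stationary. Assertions (i) and (ii) follow from the two-point estimate by the usual second moment argument (cf. \cite{DKK,BBP1}).

(i) Given $(I_{t})$, the operator $\mathcal{T}_{t}^{\kappa}$ evolves the density of one particle. Conditional independence of two particles therefore gives, for real $f$ and $g$,
\[
\mathbb{E}\langle\mathcal{T}_{t}^{\kappa}f,g\rangle^{2}=\langle f\otimes f,P_{t}^{2,\kappa}(g\otimes g)\rangle.
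\]
Now apply (\ref{gap}).

(ii) Let $(e_{k})$ be an orthonormal basis of $L_{0}^{2}(M)$ with $-\Delta e_{k}=\vartheta_{k}e_{k}$. By Weyl's law, $\sum_{k}\vartheta_{k}^{-d}<\infty$. Put $\mathcal{N}_{t}=\Vert\mathcal{T}_{t}^{\kappa}\Vert_{H^{d}\rightarrow H^{-d}}$. Then (i) gives
\[
\mathbb{E}\,\mathcal{N}_{t}^{2}\leq\sum_{k,l}\vartheta_{k}^{-d}\vartheta_{l}^{-d}\,\mathbb{E}|\langle\mathcal{T}_{t}^{\kappa}e_{k},e_{l}\rangle|^{2}\leq Ce^{-\gamma t}.
\]
Each $F^{i}$ is skew-adjoint, and its commutator with $(-\Delta)^{-d}$ has order $-2d$. So solutions satisfy $\frac{d}{dt}\Vert\rho\Vert_{H^{-d}}^{2}\leq C\Vert\rho\Vert_{H^{-d}}^{2}$, uniformly in $\kappa$. Thus $\mathcal{N}_{t}\leq C\mathcal{N}_{k}$ for $k\leq t\leq k+1$, and
\[
\mathbb{E}\sup_{t\geq0}e^{\gamma t/2}\mathcal{N}_{t}^{2}\leq C\sum_{k\geq0}e^{-\gamma k/2}<\infty.
\]
Since $\mathcal{T}_{t}^{\kappa}$ is a contraction of $L^{2}$, interpolation yields $\Vert\mathcal{T}_{t}^{\kappa}\Vert_{H^{1}\rightarrow H^{-1}}\leq\mathcal{N}_{t}^{1/d}$. Take $\Xi_{\kappa}=\sup_{t}(e^{\gamma t/4}\mathcal{N}_{t})^{1/d}$.

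(iii) Let $a>\lambda_{1}$. Choose $T,\varepsilon>0$ with $\varepsilon+\mathbb{E}\int\log\Vert D\Theta_{T}\Vert\,d\vol<aT$. The maps $\theta_{k}=\Theta_{(k+1)T}\Theta_{kT}^{-1}$ preserve volume, so $\Vert D\theta_{k}\Vert\geq1$. They are also uniformly bounded in $C^{2}$. Hence for small $r>0$,
\[
\operatorname{dist}(\theta_{k}x,\theta_{k}y)\leq e^{\varepsilon}\Vert D\theta_{k}(x)\Vert\operatorname{dist}(x,y)\quad\text{whenever }\operatorname{dist}(x,y)\leq r.
\]
We take $r$ so small that the set of these pairs has measure at most $1/2$. The stationary one-particle process is mixing by (\ref{gap}). So, by Birkhoff's theorem,
\[
\sum_{k<N}\big(\varepsilon+\log\Vert D\theta_{k}(x_{kT})\Vert\big)\leq aNT
\]
with probability tending to one as $N\rightarrow\infty$. All terms in this sum are nonnegative. Start two particles uniformly on the set $\{\operatorname{dist}(x,y)\leq re^{-aNT}\}$, whose measure is comparable to $e^{-adNT}$. The law of $x$ has a density bounded uniformly in $N$. Hence the probability that the particles are within distance $r$ at time $NT$ tends to one. By (\ref{gap}) this probability is at most $\frac{1}{2}+Ce^{-\gamma NT}e^{adNT/2}$. Therefore $a\geq2\gamma/d$.
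\end{proof}

Together with Section \ref{Section2}, this characterizes exponential mixing in terms of the control system.

\begin{theorem}
\label{thm_class}Suppose that $d\leq4$, or that $\chi(M)\neq0$, or that $\pi_{1}(M)$ has no non-abelian free subgroup. (More generally, it suffices that (O3) fails.) Let $\ell$ be the first Betti number of $M$. For every irreducible $Q$ the following are equivalent.

(i) Neither (O1) nor (O2) holds.

(ii) The estimate (\ref{gap}) holds with some $\gamma>0$ for all $n\geq1$ and $\kappa\geq0$.

(iii) Almost surely, $\Vert\mathcal{T}_{t}^{0}\Vert_{H^{1}\rightarrow H^{-1}}$ decays exponentially.

(iv) There is a control $v$ with $\liminf_{t\rightarrow\infty}t^{2\ell}\mathcal{E}_{v}(t)=0$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop_exclude}(ii), condition (i) says that the system is not rigid. So it implies (ii) by Theorem \ref{thm_gap}. The proof of Theorem \ref{thm_mixing} derives (iii) from (ii). Every path of $(I_{t})$ is a control, so (iii) implies (iv). Finally, (iv) implies (i) by Proposition \ref{prop_slow}.
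\end{proof}

\begin{corollary}
\label{cor}Under the standing assumption (\ref{trans}), the conclusions of Theorems \ref{thm_gap} and \ref{thm_mixing} hold in each of the following cases.

(i) Some element of the Lie algebra generated by the $F^{i}$ has a hyperbolic zero.

(ii) $M$ is a surface with $\chi(M)<0$.

(iii) $M=S^{2}$, and there is no metric for which all $F^{i}$ are Killing fields.

(iv) $M=\mathbb{T}^{2}$, and (O2) fails.

In (iii) and (iv) the stated condition is also necessary for exponential mixing.
\end{corollary}

\begin{proof}
Case (i) follows from Proposition \ref{prop_exclude}(i). Suppose that a system on a surface is rigid, and let $q$ be the invariant tensor from that proposition. If $q$ has rank one, its kernel is a line field and $\chi(M)=0$. If it has rank two, it is a metric of constant curvature for which the $F^{i}$ are Killing fields, and $\chi(M)\geq0$ by Bochner's theorem. This proves (ii) and (iii).

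On $\mathbb{T}^{2}$, (O3) fails, and we show that (O1) implies (O2). If $du$ has rank two, then $|du|^{2}$ is flat and the flows are translations. If $du$ has rank one, then $u(M)$ is a circle on which the flows act by rotations, and we pull back its arc length form. This proves (iv).

Necessity follows from Proposition \ref{prop_slow}, since an invariant metric has invariant finite-dimensional eigenspaces and hence gives (O1).
\end{proof}

\begin{example}
\label{ex_hopf}Take Hamiltonians $h_{0},\ldots,h_{m}$ on $S^{2}$ whose vector fields satisfy (\ref{trans}) and the condition in Corollary \ref{cor}(iii). Let $\theta$ be the standard contact form on $S^{3}$. Let $F^{i}$ be the vector field which preserves $\theta$ and for which $\theta(F^{i})$ is the lift of $h_{i}$ under the Hopf map. Its flow preserves volume, commutes with the Hopf circle action, and covers the Hamiltonian flow. It is transitive on the fibre over a critical point of $h_{i}$ with nonzero critical value. Hence (\ref{trans}) holds on $S^{3}$.

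Conditions (O2) and (O3) fail since $S^{3}$ is simply connected. Suppose that (O1) holds, and split $u$ into Fourier components along the fibres. If only the weight zero occurs, then $u$ descends to $S^{2}$. Otherwise the products $f\bar{g}$ of components of a fixed nonzero weight span a finite-dimensional invariant space on $S^{2}$. This space contains a nonconstant function, because sections of a nontrivial line bundle have zeros. In both cases (O1) holds on $S^{2}$, which is excluded.

So the system on $S^{3}$ is exponentially mixing. Yet the covectors $\theta_{x}$ are never expanded, and the graph of every Hopf rotation is invariant for the two-point motion. Thus the criteria of \cite{DKK,BCG,DD} do not apply.
\end{example}

\begin{remark}
\label{rem_open}We have not determined which systems satisfying (O3) have the gap property. A necessary condition is that the holonomy group $\Gamma$ has a spectral gap for the left regular representation $R$ on $L_{0}^{2}(K)$. Indeed, let $v_{k}$ be almost $\Gamma$-invariant unit vectors, and define $u_{k}(x)=R(\delta(x))^{-1}v_{k}$ on a relatively compact fundamental domain in $\tilde{M}$. Then $R(\exp t\omega(F^{i}))\,u_{k}\circ\Phi_{t}^{i}-u_{k}\rightarrow0$, locally uniformly in $t$. The means of the $u_{k}$ are almost $K$-invariant and therefore tend to zero. By Lemma \ref{lem_tensor} the gap property fails, and then so does (\ref{gap}).

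Every finitely generated dense subgroup $\Gamma\subset K$ occurs in this way. Map a cocompact surface group $\Lambda\subset SL_{2}(\R)$ of large genus onto $\Gamma$, embed it diagonally, and let $M=(SL_{2}(\R)\times K)/\Lambda$, with fields $F^{i}$ given by a basis of the Lie algebra. Here (O2) fails because the Lie algebra is perfect. Condition (O1) fails because $SL_{2}(\R)$ has dense orbits and no nontrivial finite-dimensional orthogonal representation. Hence deleting (O3) from Definition \ref{def_rigid} in Theorem \ref{thm_gap} would prove that every such $\Gamma$ has a spectral gap. This is a well-known open problem; see Bourgain and Gamburd \cite{BoG} for subgroups of $SU(2)$ with algebraic entries.
\end{remark}

\end{document}
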